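\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Ups}{\Upsilon}
\newcommand{\ug}{\underline g}
\newcommand{\uBox}{\underline\Box}
\newcommand{\bhm}{\mathfrak m}
\newcommand{\bha}{\mathbf a}
\newcommand{\bfc}{\mathbf c}
\newcommand{\bfd}{\mathbf d}
\newcommand{\bfp}{\mathbf p}
\newcommand{\sfH}{\mathsf H}
\newcommand{\sfR}{\mathsf R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
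\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title[Nonlinear stability of Myers--Perry black holes]{Nonlinear stability of slowly rotating Myers--Perry black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that slowly rotating Myers--Perry black holes, including the Schwarzschild--Tangherlini black hole, are nonlinearly stable solutions of the Einstein vacuum equation in every spacetime dimension $n+1\geq5$. Without any symmetry assumption, small asymptotically flat perturbations of the initial data evolve into spacetimes which converge at a polynomial rate to a boosted and translated Myers--Perry metric. We use ordinary harmonic coordinates, in which both the residual gauge freedom and the propagation of the gauge condition are governed by the scalar wave operator. The main analytic input is a high frequency estimate for time-dependent perturbations of the linearized operator. It reduces the spectral theory to that of the non-rotating black hole at bounded frequencies. The motion of the black hole is tracked by a modulation equation, and its final parameters are found by a degree argument.
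\end{abstract}

\maketitle

\section{Introduction}

The stability problem for Kerr black holes has recently been solved. Linear stability was proved by Dafermos--Holzegel--Rodnianski \cite{DHR} for the Schwarzschild metric, by Andersson--B\"ackdahl--Blue--Ma \cite{ABBM} and H\"afner--Hintz--Vasy \cite{HHV} for slow rotation, and in \cite{HHV2} in general. The nonlinear theorems of Dafermos--Holzegel--Rodnianski--Taylor \cite{DHRT} and of Klainerman--Szeftel and Giorgi--Klainerman--Szeftel \cite{KS,GKS} were extended to the full subextremal range by Hintz \cite{HintzKerr} and Szeftel \cite{Szeftel}.

In dimension $n+1\geq5$, the role of the Kerr family is played by the Myers--Perry metrics $g_b$ \cite{MP}. They depend on a mass parameter and an antisymmetric matrix, $b=(\bhm,\bha)\in(0,\infty)\times\mathfrak{so}(n)$, and solve
\begin{equation}\label{EqEin}
 \Ric(g)=0.
\end{equation}
For $b_0=(1,0)$ one obtains the Schwarzschild--Tangherlini metric
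\begin{equation}\label{EqST}
 g_0:=g_{b_0}=-\mu\,dt_s^2+\mu^{-1}d\varrho^2+\varrho^2g_{\Sph^{n-1}},\qquad\mu=1-\varrho^{2-n}.
\end{equation}
Numerical work shows that rapid rotation causes instabilities in high dimensions \cite{DHS}. For slow rotation, \emph{linear} stability was predicted in \cite[\S1.3]{HHV}. The present paper proves \emph{nonlinear} stability.

In \S\ref{SK} we write $g_b$, for $b$ near $b_0$, as a stationary metric $g_b(x)$ in harmonic coordinates $(t,x)\in\R\times\R^n$ which extend across the future event horizon. Put $r=|x|$. We fix radii $r_0<r_-$ slightly smaller than the horizon radius $r_H$ of $g_0$, and denote by $(\gamma_b,k_b)$ the initial data of $g_b$ on $\Sigma=\{t=0,\ r\geq r_0\}$.

\begin{thm}\label{ThmI}
Let $n\geq4$, $0<\alpha'<\alpha\leq\frac12$ and $j_0\in\mathbb N$. There exist $K_*\in\mathbb N$ and $\eps_0,C>0$ with the following property. Let $|b_1-b_0|\leq\eps_0$ and $0<\eps\leq\eps_0$. Let $(\gamma,k)$ be a smooth solution of the vacuum constraint equations on $\Sigma$ with
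\begin{equation}\label{EqData}
 |\pa_x^I(\gamma-\gamma_{b_1})|+r|\pa_x^I(k-k_{b_1})|\leq\eps\,r^{-\frac{n-1}2-\alpha-|I|},\qquad|I|\leq K_*.
\end{equation}
Then there are final parameters $b$, a velocity $\bfc\in\R^n$ and a position $x_\infty\in\R^n$ with $|b-b_1|+|\bfc|+|x_\infty|\leq C\eps$, and a smooth solution $g$ of \eqref{EqEin} in harmonic coordinates on
\[
 \{t\geq-\bfc\cdot x,\ r\geq r_-\},
\]
which attains the data $(\gamma,k)$ on the hyperplane $t=-\bfc\cdot x$, identified with $t=0$ by a Lorentz boost, and which satisfies
\begin{equation}\label{EqDecay}
 |g(t,x)-g_b(x-x_\infty)|\leq C\eps\min\bigl(r^{-\frac{n-1}2},\la t\ra^{-\alpha'}\bigr).
\end{equation}
Moreover, there is a curve $\bfd(t)\to x_\infty$ such that, for bounded $r$, the tensor $g-g_b(x-\bfd(t))$ and its derivatives of order $\leq j_0$ are $O(\eps\la t\ra^{-1/2-\alpha'})$.
\end{thm}

The data are subject to no symmetry or codimension condition, and their mass may differ from that of $g_{b_1}$. The normalization $\bhm\approx1$ is achieved by scaling. The solution contains a black hole together with its entire exterior. Indeed, $dr$ is timelike near $r=r_-$, so no causal curve escapes from there. The proof also gives $|\pa g|\lesssim r^{-5/4}$, so null geodesics which are outgoing at large $r$ are future complete.

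To our knowledge, the nonlinear stability of an asymptotically flat vacuum black hole in dimension $\geq5$ was previously known only in symmetry classes. The closest results are due to Dafermos--Holzegel \cite{DH} (orbital stability) and Holzegel \cite{Holzegel} (asymptotic stability). Both concern Bianchi~IX perturbations of \eqref{EqST} with $n=4$, for which the problem is $(1+1)$-dimensional.

\subsection{Ingredients of the proof}

\begin{enumerate}
\item \emph{The gauge.} In the wave map gauge of \cite{HHV}, gauge potentials and gauge violations solve the wave equation on 1-forms. This equation has a zero mode, which is the reason for using constraint damping there. In true harmonic coordinates, with a suitable form of the reduced equation, both solve the \emph{scalar} wave equation (Lemma~\ref{LemmaId}). The reduced equation is also invariant under translations and boosts.

\item \emph{High frequencies.} We show that on small time-dependent perturbations of $g_0$, high order local energy norms are controlled by low order ones (Proposition~\ref{PropHF}). At the trapped set we adapt Dyatlov's argument \cite{Dyatlov} and use Hintz's pseudodifferential inner products \cite{HintzInner}; for asymptotically stationary backgrounds, see \cite{HintzTrap,HintzII}. All other estimates may then lose derivatives, a division of labor which is in the spirit of \cite{DHRT2}.

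\item \emph{Low frequencies.} We do not expand the resolvent at zero energy. A compactness argument bounds the time derivative of a solution, modulo translations of the black hole. The solution itself is recovered from its energy, momentum and angular momentum, whose time derivatives are quadratically small.

\item \emph{Decay.} We use the $r^p$-method of Dafermos--Rodnianski \cite{DR}. The position of the black hole converges more slowly than the rest of the metric. We therefore modulate it, as in soliton theory \cite{Weinstein}, but as a function of retarded time. The other parameters are selected topologically, as in \cite{CMM,DHRT}.
\end{enumerate}

Apart from standard facts about wave equations, pseudodifferential operators and ADM charges, the only input is the mode analysis of the linearized Einstein equation on \eqref{EqST}. It is due to Kodama and Ishibashi \cite{KI,IK,Kodama} and Hung--Keller--Wang \cite{HKW}, and is stated as Theorem~\ref{ThmKI}.

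\subsection{Further related work}

Scalar waves on \eqref{EqST} were studied by Schlue \cite{Schlue}. For five-dimensional Myers--Perry spacetimes see Laul--Metcalfe--Tikare--Tohaneanu \cite{LMTT} and Peters \cite{Peters}. Maxwell fields are considered by Martini \cite{Martini}. For linearized gravity on \eqref{EqST}, \cite{HKW} proves boundedness of the master quantities in all dimensions, and decay in dimensions $\leq6$. Harmonic coordinates were used for the stability of Minkowski space in \cite{LR,CCL}, and generalized harmonic gauges for the stability of Kerr--de~Sitter in \cite{HV}. Horizon-penetrating harmonic coordinates on Kerr go back to Cook--Scheel \cite{CS}. Our splitting of local energy estimates by frequency resembles that of \cite{MST} for non-trapping operators.

\subsection{Future directions}

We do not attempt to obtain sharp decay rates or expansions at null infinity. The case $n=3$ is not covered, since we use throughout that $g_b$ is a short range perturbation of the Minkowski metric. It would be interesting to treat all subextremal parameters for $n=4$, and to couple to the Maxwell equations.

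\subsection{Outline of the paper}

Sections~\ref{SK}--\ref{SM} treat the geometry, the gauge-fixed operator and its modes. Linear estimates near infinity, at high frequencies and at low frequencies are proved in \S\ref{SF}, \S\ref{SH} and \S\ref{SR}. In \S\ref{SD} we derive the nonlinear a priori estimate, and in \S\ref{SPf} we prove Theorem~\ref{ThmI}.

\section{The spacetime manifold and the Myers--Perry family of metrics}\label{SK}

We work on $\R_t\times X$, where $X=\{r\geq r_-\}\subset\R^n$ and $n\geq4$. Tensors are identified with their Cartesian components, and $\pa=(\pa_t,\pa_x)$. The Minkowski metric and its wave operator are $\ug$ and $\uBox$. We write $f\in\cS^j$ if $|\pa_x^If|\lesssim r^{j-|I|}$ for all $I$.

\subsection{Harmonic coordinates}

Parameterize the exterior of a compact subset of $\R^n$ by $y=(\varrho+\bha)\omega$, $\omega\in\Sph^{n-1}$. Put $\Pi=\det(\varrho+\bha)$ and $J=\Pi\,\omega\cdot(\varrho+\bha)^{-1}\omega$, so that $dy=J\,d\varrho\,d\omega$. The Kerr--Schild form of the Myers--Perry metric \cite{MP} is
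\begin{equation}\label{EqKS}
 -dt_0^2+dy^2+\bhm\varrho J^{-1}(dt_0+\omega\cdot dy)^2 .
\end{equation}
For $b$ near $b_0$, the event horizon lies at the simple root $\varrho_b\approx1$ of $\Pi/\varrho-\bhm\varrho$.

\begin{lemma}\label{LemmaHarm}
For some $r_0<r_H$ and all $b$ near $b_0$, there are harmonic coordinates $(t,x)$ in which \eqref{EqKS} is a stationary metric $g_b$ on a neighborhood of $\{r\geq r_0\}$, with $dt$ timelike. It is invariant under $x\mapsto-x$, and
\begin{equation}\label{EqAsy}
 g_b-\ug\in\cS^{2-n},\qquad g_{(\bhm,\bha)}-g_{(\bhm,0)}\in\cS^{1-n},
\end{equation}
with smooth dependence on $b$.
\end{lemma}
\begin{proof}
The determinant of \eqref{EqKS} is $-1$, and its wave operator is
\[
 -\pa_{t_0}^2+\Delta_y-J^{-1}(\pa_\varrho-\pa_{t_0})\,\bhm\varrho\,(\pa_\varrho-\pa_{t_0}).
\]
The level sets of $\varrho$ are confocal ellipsoids. One has $\nabla\varrho=\Pi J^{-1}(\varrho^2-\bha^2)^{-1}y$ and $\Delta_yf(\varrho)=J^{-1}(\Pi f'/\varrho)'$. Hence $t=t_0+\mathsf T(\varrho)$ and $x=\mathsf S(\varrho)y$, with $\mathsf S$ a matrix commuting with $\bha$, are harmonic provided
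\[
 \mathsf T'=\frac{\bhm(\varrho_b-\varrho)}{\Pi/\varrho-\bhm\varrho},\qquad
 \Bigl(\frac\Pi\varrho\mathsf S'\Bigr)'+2\Pi(\varrho^2-\bha^2)^{-1}\mathsf S'=\bigl(\bhm\varrho(\mathsf S(\varrho+\bha))'\bigr)'(\varrho+\bha)^{-1}.
\]
The function $\mathsf T$ is smooth. The equation for $\mathsf S$ has a regular singular point at $\varrho_b$, with indicial roots $0$ and $O(|b-b_0|)$. It thus has a smooth solution with $\mathsf S(\varrho_b)=1$, depending smoothly on $b$. Infinity is a regular singular point with exponents $0$ and $-n$, so $\mathsf S$ has a limit there.

For $b=b_0$, the radius $r=\varrho\mathsf S$ solves $(\varrho^{n-1}\mu r')'=(n-1)\varrho^{n-3}r$. Therefore $r,r'>0$ on a neighborhood of $[1,\infty)$, and the limit of $\mathsf S$ is positive. For $b$ near $b_0$ we can thus normalize the solutions so that
\[
 \mathsf S=1-\tfrac{\bhm}{2n-4}\varrho^{2-n}+\cS^{1-n},\qquad\mathsf T=\tfrac{\bhm}{n-3}\varrho^{3-n}+\cS^{2-n},
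\]
and $y\mapsto x$ is a diffeomorphism. These expansions give \eqref{EqAsy}. Finally, $g_0^{-1}(dt,dt)=-(1-\varrho^{2-2n})/\mu<0$.
\end{proof}

\subsection{The null-geodesic flow}\label{SsFlow}

For a metric with $dt$ timelike, the null covectors are $\zeta=-\lambda_\pm\,dt+\xi\cdot dx$, where $\lambda_+>\lambda_-$ and $\lambda_-(t,x,\xi)=-\lambda_+(t,x,-\xi)$. The vector field $\sfH=\pa_t+H_{\lambda_+}$ generates the null-geodesic flow, parameterized by $t$. Let $\eta\in T^*\Sph^{n-1}$ denote the angular part of $\xi$. For $g_0$, the conservation of $\lambda_+$ and $|\eta|$ gives the following familiar picture, cf.\ \cite{Vasy}, \cite[\S3.4]{HHV}.

The set $\cR=\{r=r_H,\ \eta=0,\ \xi_r>0\}$ of horizon generators is a source. Near $\cR$, the function $e_\cR=(r-r_H)^2+|\eta|^2/\xi_r^2$ satisfies
\begin{equation}\label{EqRed}
 \sfH e_\cR\geq c\,e_\cR,\qquad\sfH\log|\xi|\leq-c\qquad(c>0).
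\end{equation}

The potential $\mathcal V=\mu\varrho^{-2}$ has one critical point in $\varrho>1$, a non-degenerate maximum. Let $s$ be the tortoise coordinate vanishing there, and write $\xi=\xi_s\,ds+\eta$. Let $\Gamma$ be the trapped set, which lies over $s=0$. Near $\Gamma$, the trajectories which tend to $\Gamma$ as $t\to-\infty$ form the smooth hypersurface
\[
 \xi_s=F_0(s)|\eta|,\qquad F_0=\operatorname{sgn}(s)\sqrt{\mathcal V(0)-\mathcal V(s)}+\sqrt{\mathcal V(0)}\,\tfrac{d}{ds}(t-t_s).
\]
From now on $y=\xi_s/|\eta|-F_0(s)$. With $\mathsf z=(\omega,\eta/|\eta|)\in S^*\Sph^{n-1}$, the flow near $\Gamma=\{s=y=0\}$ is
\begin{equation}\label{EqFlow}
 \dot s=\nu s+O(s^2+|y|),\qquad\dot y=-\bigl(\nu+O(|s|+|y|)\bigr)y,\qquad\dot{\mathsf z}=\varpi(s,y)Z_0 .
\end{equation}
Here $\nu>0$, $\varpi$ is smooth, and $Z_0$ is the geodesic vector field of the sphere.

As $t\to-\infty$, every trajectory over $X$ tends to $\cR$, to $\Gamma$, or to $r=\infty$.

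\section{The gauge-fixed Einstein operator}\label{SOp}

\subsection{Structure of the linearization}

The coordinates are harmonic for $g$ if and only if $\Ups_\nu(g)=g^{\kappa\lambda}(\pa_\kappa g_{\lambda\nu}-\frac12\pa_\nu g_{\kappa\lambda})$ vanishes. Define
\begin{equation}\label{EqP}
 \cP(g)_{\mu\nu}=-2\Ric(g)_{\mu\nu}+\pa_\mu\Ups_\nu+\pa_\nu\Ups_\mu=g^{\kappa\lambda}\pa_\kappa\pa_\lambda g_{\mu\nu}+\mathsf N_{\mu\nu}(g)(\pa g,\pa g).
\end{equation}
It is important that $\Ups$ is differentiated by \emph{partial} derivatives. The equation $\cP(g)=0$ is invariant under Poincar\'e transformations, and $\cP(g_b)=0$. Put
\[
 L=D_{g_0}\cP=\Box+A^\kappa\pa_\kappa+A_0,\qquad\mathsf C=D_{g_0}\Ups,\qquad(\mathsf Bh)_\nu=\nabla^\mu h_{\mu\nu}-\tfrac12\pa_\nu\operatorname{tr}_{g_0}h .
\]
Here $\Box=g_0^{\kappa\lambda}\pa_\kappa\pa_\lambda$ is the scalar wave operator of $g_0$, acting on each component, and $A^\kappa\in\cS^{1-n}$, $A_0\in\cS^{-n}$. The operator $\mathsf C-\mathsf B$ has order $0$.

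\begin{lemma}\label{LemmaId}
For vector fields $V$ and symmetric 2-tensors $h$,
\begin{equation}\label{EqId}
 \mathsf C(\cL_Vg_0)_\nu=(g_0)_{\nu\lambda}\Box V^\lambda,\qquad\mathsf BLh=\Box\,\mathsf Ch .
\end{equation}
\end{lemma}
\begin{proof}
We have $g^{\lambda\nu}\Ups_\nu(g)=-\Box_gx^\lambda$ and $\Box_{\phi^*g}x^\lambda=\phi^*\Box_g(x^\lambda\circ\phi^{-1})$. Differentiating along the flow $\phi$ of $V$ gives the first identity. When $\mathsf B$ is written in coordinates, the Christoffel symbols cancel, except for a multiple of $\Ups(g_0)=0$. Thus $(\mathsf Bh)_\nu=g_0^{\kappa\lambda}(\pa_\kappa h_{\lambda\nu}-\frac12\pa_\nu h_{\kappa\lambda})$, and $\mathsf B$ maps $\pa_\mu C_\nu+\pa_\nu C_\mu$ to $\Box C_\nu$. The second identity now follows from the Bianchi identity $\mathsf B\circ D_{g_0}\Ric=0$.
\end{proof}

Let $G(\zeta)=g_0^{-1}(\zeta,\zeta)$. Up to the scalar term which is already present for $\Box$, polarizations of solutions of $Lh=0$ are transported along $G=0$ by $\mathcal T=H_G+A^\kappa\zeta_\kappa$.

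\begin{lemma}\label{LemmaSub}
For every $\kappa>0$ there is a positive definite inner product on symmetric 2-tensors, depending smoothly on the point of $\Gamma$, stationary and homogeneous of degree $0$, for which solutions of $\mathcal Th=0$ satisfy $|\frac d{dt}|h||\leq\kappa|h|$.
\end{lemma}
\begin{proof}
For null $\zeta$, let $\mathcal E_1=\{\zeta\otimes_sV^\flat\}$, and let $\mathcal E_2\supset\mathcal E_1$ be the kernel of the principal symbol $\mathsf B(\zeta)$ in the space $\mathcal E$ of all symmetric 2-tensors. By \eqref{EqId}, $L(\cL_Vg_0)$ is obtained from $\Box V$ by an operator with the same principal symbol as $V\mapsto\cL_Vg_0$. Comparing the second order symbols on $G=0$ in this identity, and in $\mathsf BL=\Box\mathsf C$, gives
\[
 \mathcal T(\zeta\otimes_sV^\flat)=\zeta\otimes_s(H_GV)^\flat,\qquad\mathsf B(\zeta)\mathcal Th=H_G(\mathsf B(\zeta)h).
\]
So $\mathcal T$ preserves $\mathcal E_1\subset\mathcal E_2$, and is trivial on $\mathcal E_1\cong\R^{n+1}$ and on $\mathcal E/\mathcal E_2\cong\R^{n+1}$.

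Modulo order $0$, the difference $L-\nabla^\kappa\nabla_\kappa$ consists of the symmetrized gradient of $(\mathsf C-\mathsf B)h$ and a multiple of $\mathsf Ch$. The symbol of the first has range in $\mathcal E_1$, and that of the second vanishes on $\mathcal E_2$. Hence $\mathcal T$ induces parallel transport on $\mathcal E_2/\mathcal E_1$. This quotient is the space of trace-free symmetric 2-tensors on $\zeta^\perp/\R\zeta$, on which $g_0$ is positive definite.

In a smooth splitting, $\mathcal T$ is therefore block triangular with norm-preserving diagonal blocks. Since $\Gamma$ is compact modulo dilations and time translations, rescaling the three summands makes the other blocks as small as we like.
\end{proof}

\subsection{Zero modes and charges}\label{SsCharge}

Let $z_i=-\pa_ig_0\in\cS^{1-n}$ be the translation modes, and $\cK_0$ their span. Let $\cK$ be the span of $\cK_0$, of the derivatives $\pa_bg_b|_{b_0}$, and of the boost modes
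\[
 \cL_{x^i\pa_t+t\pa_i}g_0\in-tz_i+\cS^{2-n}.
\]
All elements of $\cK$ are annihilated by $L$, $\mathsf C$ and $D_{g_0}\Ric$.

Fix $R_0>r_H$ and an $\R^n$-valued functional $\ell$ on tensors over $X$, given by integration against test tensors supported in $\{r_-<r<R_0\}$, such that $\ell(v\cdot z)=v$ for $v\in\R^n$. Fix also a cutoff $\chi(r)$ equal to $0$ for $r\leq2R_0$ and to $1$ for $r\geq3R_0$.

Let $V$ range over $\pa_t$, $\pa_i$ and the rotations $\Omega_{ij}=x^i\pa_j-x^j\pa_i$. By \eqref{EqAsy}, $\cL_{\chi V}g_b\in\cS^{1-n}$. Let $q_b(H)(t)$ be the vector of symplectic products, for linearized gravity at $g_b$, of a tensor $H$ with the $\cL_{\chi V}g_b$ on a level set of $t$. We use the following standard properties \cite[\S2]{HW}. First,
\begin{equation}\label{Eqq}
 q_b(H)=\int(\mathsf k_1\cdot\pa H+\mathsf k_0\cdot H)\,dx,\qquad\frac d{dt}q_b(H)=\int\mathsf k_2\cdot D_{g_b}\Ric(H)\,dx,
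\end{equation}
where $\mathsf k_1,\mathsf k_2\in\cS^{1-n}$ and $\mathsf k_0\in\cS^{-n}$ are smooth in $b$ and vanish for $r\leq2R_0$. (The second formula is Green's identity.) Second, if $D_{g_b}\Ric(H)=0$, the integrand of $q_b(H)$ is a divergence. Up to non-zero constants, $q_b(H)$ then consists of the linearized ADM energy, momentum and angular momentum of $H$. Writing $q=q_{b_0}$, we deduce
\begin{equation}\label{EqqIso}
 q_b(\pa_ig_b)=0,\qquad q\colon\cK/\cK_0\to\R\oplus\R^n\oplus\mathfrak{so}(n)\ \text{is an isomorphism.}
\end{equation}
Indeed, the energy and momentum of $\pa_ig_b$ vanish because it lies in $\cS^{1-n}$, and its angular momentum vanishes by parity. The map $q$ is block diagonal by $O(n)$-equivariance. The blocks are invertible because the charges of a Myers--Perry metric with velocity $\bfc$ are, to first order, non-zero multiples of $\bhm$, $\bhm\bfc$ and $\bhm\bha$.

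\section{Mode analysis}\label{SM}

In this section, all tensors are finite sums of spherical harmonics. A \emph{mode} of frequency $\sigma$, $\Im\sigma\geq0$, is a smooth solution $e^{-i\sigma t}h(x)$ with the following behavior at infinity. If $\sigma\neq0$, then $e^{-i\sigma r}h\in\cS^j$ for some $j$. If $\sigma=0$, then $h\in\cS^j$ for some $j<0$.

For $\Box$ and $L$, the equation for $h$ is a system of ODEs in $r$ with a regular singular point at $r_H$. Thus a smooth solution which vanishes for $r>r_H$ vanishes identically. For $\sigma\neq0$, every solution near infinity has the form
\begin{equation}\label{EqInOut}
 r^{-\frac{n-1}2}\bigl(e^{i\sigma r}(a_+(\omega)+\cS^{-1})+e^{-i\sigma r}(a_-(\omega)+\cS^{-1})\bigr),
\end{equation}
and it satisfies the condition above if and only if $a_-=0$. We recall the known results on $D_{g_0}\Ric$. `Pure gauge' means of the form $\cL_Vg_0$ with $V$ smooth in $\varrho>1$.

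\begin{thm}\label{ThmKI}
Let $h$ be a smooth solution of $D_{g_0}\Ric(h)=0$ in $\varrho>1$, built from one scalar, vector or tensor harmonic of degree $l$.
\begin{enumerate}
\item \cite[Theorem~1]{HKW}. If $l\leq1$, then $h$ is a linearized Myers--Perry metric plus pure gauge.
\item \cite{KI}, \cite[\S2]{IK}. Let $l\geq2$, and let $h$ have frequency $\sigma\neq0$. There is a function $\Phi(s)$, whose vanishing implies that $h$ is pure gauge, with $-\Phi''+U\Phi=\sigma^2\Phi$. The potential $U$ is real, is exponentially small as $s\to-\infty$ and $O(s^{-2})$ as $s\to\infty$, and $-\pa_s^2+U\geq0$ on $L^2(\R)$. The function $e^{-i\sigma t_s}\Phi$ is obtained from $h$ by a differential operator whose coefficients are smooth at the future horizon and are symbols at infinity.
\item \cite[\S\S2, 4]{Kodama}. Let $l\geq2$, and let $h$ be stationary. There is a gauge-invariant function $Y(\varrho)$, whose vanishing implies that $h$ is pure gauge, with $(AY')'=BY$. With $l_*=l(l+n-2)$, the pair $(A,B)$ in the tensor, vector and scalar cases is
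\begin{gather*}
 \bigl(\varrho^{n-1}\mu,\ l_*\varrho^{n-3}\bigr),\qquad\bigl(\varrho^{n+1},\ (l_*-n+1)\varrho^{n-1}/\mu\bigr),\\
 \bigl(\varrho^{n+1}\mu^2,\ \varrho^{n-1}\mu\,(l_*-2n+4+(n-3)\mu)\bigr).
\end{gather*}
If $h\in\cS^j$ with $j<0$, then $Y\to0$ as $\varrho\to\infty$.
\end{enumerate}
\end{thm}

In the notation of \cite{Kodama}, $Y$ is $H_T$, $F_t/\varrho$ or $\varrho^{n-3}(F^r_r-2F)$. It is smooth at $\varrho=1$ when $h$ is smooth at the future horizon. In the scalar case this uses the field equation $F^r_t=0$, by which $F^r_r$ is the same in static and in ingoing coordinates.

\begin{prop}\label{PropModes}
The operator $\Box$ has no non-zero modes. The operator $L$ has no non-zero modes with $\sigma\neq0$, and its modes with $\sigma=0$ lie in $\cK$.
\end{prop}
\begin{proof}
\pfstep{The radial equations.} In part (2) of Theorem~\ref{ThmKI}, a mode gives a function $\Phi$ which behaves like $e^{i\sigma|s|}$ at both ends. If $\Im\sigma>0$, then $\Phi\in L^2$ and $\sigma^2\notin[0,\infty)$, so $\Phi=0$. If $\sigma$ is real, the constancy of $\Im(\bar\Phi\Phi')$ makes both leading coefficients vanish, and again $\Phi=0$.

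In part (3), $AYY'$ vanishes at $\varrho=1$; in the vector case this holds because the equation forces $Y(1)=0$. Since $(AYY')'=AY'^2+BY^2\geq0$, the function $Y^2$ is non-decreasing. Hence $Y=0$.

The radial equation of $\Box$ is the tensor type equation, now with any $l\geq0$, and its potential is positive. The same arguments show that $\Box$ has no modes. They also show that its smooth stationary solutions of degree $l$ grow exactly like $r^l$.

\pfstep{Reduction to a gauge potential.} Let $h$ be a mode of $L$. By \eqref{EqId}, the components of $\mathsf Ch$ are modes of $\Box$. So $\mathsf Ch=0$, and $D_{g_0}\Ric(h)=0$. By Theorem~\ref{ThmKI}, $h=\cL_Vg_0$ in $\varrho>1$. For $\sigma=0$, this holds after subtracting a linear combination of the $\pa_bg_b|_{b_0}$. For $\sigma\neq0$, a Myers--Perry term is removed by applying $\pa_t$.

The equation $\cL_Vg_0=h$ gives a linear ODE for $(V,\nabla V)$ along radial lines, with smooth coefficients and source. So $V$ is smooth up to the future horizon. By \eqref{EqId}, $\Box V^\lambda=0$. Moreover, $(\pa_t+i\sigma)V$ is a Killing field of $g_0$, hence a combination of $\pa_t$ and rotations.

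\pfstep{Non-zero frequencies.} After subtracting a Killing field, $V$ has frequency $\sigma$ and thus has the form \eqref{EqInOut}. The incoming coefficient of $\cL_Vg_0$ is a non-zero multiple of $(dt+dr)\otimes_sa_-^\flat$. Therefore $a_-=0$. Thus $V$ is a mode of $\Box$, and $V=0$.

\pfstep{Zero frequency.} Now $V=tV_1+V_2$, with $V_1$ Killing and $V_2$ stationary, and $\Box V_2\in\cS^{2-n}$. So $V_2$ is $O(r^{1/2})$, or has a homogeneous polynomial as its leading term. Suppose that the leading part of $V$ in $(t,x)$ has positive degree. Since $\cL_Vg_0$ decays, this part is a Killing field of $\ug$. It contains no term $t\pa_i$, so it is a rotation, which we subtract. Then $V$ is stationary, harmonic and $O(r^{1/2})$, hence constant. Thus $\cL_Vg_0\in\cK_0$.
\end{proof}

\section{Estimates near infinity}\label{SF}

Put $\beta=\frac12+\alpha'$. Fix $p$, and then $0<\delta<\frac1{100}$, such that
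\begin{equation}\label{EqPar}
 2\beta(1+2\delta)<p<1+2\alpha,\qquad p\leq2-6\delta .
\end{equation}
Let $u=t-\rho(r)$, where $0\leq\rho\leq r$ is smooth, vanishes for $r\leq R_0$, and equals $r$ for $r\geq2R_0$. On $[0,T]\times X$ or $[0,T]\times\R^n$, define
\begin{align*}
 \|\phi\|_{m,\beta'}&=\|\la u\ra^{\beta'}\la r\ra^{-3/2-\delta}\phi\|_{L^2}+\sum_{|I|\leq m}\|\la u\ra^{\beta'}\la r\ra^{-1/2-\delta}\pa\pa^I\phi\|_{L^2},\\
 \|f\|_m^*&=\sum_{|I|\leq m}\|\la r\ra^{1/2+\delta}\pa^If\|_{L^2}.
\end{align*}
We write $\|\phi\|_m=\|\phi\|_{m,0}$, and $\|\phi\|_{m;U}$ for the norm over a subset $U$. Throughout, $T\geq2$, and \emph{all constants are independent of $T$}. The estimates are a priori estimates for smooth functions which decay at spatial infinity and have finite norms.

\begin{definition}
An operator $P$ is an \emph{$\eps$-perturbation of $L$ of order $N$} if $P-L=a^{\kappa\lambda}\pa_\kappa\pa_\lambda+a^\kappa\pa_\kappa+a$ has real coefficients, $a^{\kappa\lambda}$ is scalar, and
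\[
 |\pa^Ia^{\kappa\lambda}|+|\pa^Ia^\kappa|+r|\pa^Ia|\leq\eps r^{-5/4},\qquad|I|\leq N.
\]
No decay in $t$ is assumed.
\end{definition}

Write $\bar D\phi=\bigl((\pa_t+\pa_r)\phi,\ r^{-1}\nabla_\omega\phi,\ \la r\ra^{-1}\phi\bigr)$. We recall the local energy estimate, see \cite{MS,DR}.

\begin{lemma}\label{LemmaLE}
For $R$ large, $\eps$ small, and $\phi$ supported in $r\geq R/2$, an $\eps$-perturbation $P$ satisfies
\begin{equation}\label{EqLE}
 \|\phi\|_0\lesssim\|\pa\phi(0)\|_{L^2}+\|P\phi\|_0^*.
\end{equation}
The same holds for $\uBox$ and all $\phi$ on $[0,T]\times\R^n$. Moreover, for $\tau\geq1$,
\begin{align}
 \|\phi\|_{0;\{t-r\geq\tau\}}&\lesssim\|\bar D\phi\|_{L^2(t-r=\tau)}+\|\uBox\phi\|^*_{0;\{t-r\geq\tau\}},\label{EqLEin}\\
 \|\phi\|_{0;\{r-t\geq\tau\}}&\lesssim\|\pa\phi(0)\|_{L^2(r\geq\tau)}+\|\uBox\phi\|^*_{0;\{r-t\geq\tau\}}.\label{EqLEout}
\end{align}
\end{lemma}

These estimates follow from the multiplier $C\pa_t+(1-(1+r)^{-2\delta})(\pa_r+\frac{n-1}{2r})$ and Hardy's inequality. The perturbation is absorbed because $1+2\delta<\frac54$.

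\begin{lemma}\label{Lemmarp}
Let $\phi$ be supported in $r\geq2R_0$. For $\frac12<\beta'\leq\beta$, put
\[
 \mathcal A_{\beta'}=\|r^{p/2}\pa\phi(0)\|_{L^2}+\|r^{p/2}\la u\ra^{\beta'}\uBox\phi\|_{L^2}.
\]
Then, for some fixed $\beta_1$ with $\max(\frac12,\beta-\frac14)<\beta_1<\beta$,
\begin{equation}\label{Eqrp}
 \|\phi\|_{0,\beta'}+\sup_{t,r}r^{\frac{n-1}2}\|\phi\|_{L^2(\Sph^{n-1})}\lesssim\mathcal A_{\beta'},\qquad\|\la u\ra^{\beta-1/2}\bar D\phi\|_{L^2}\lesssim\mathcal A_{\beta_1}.
\end{equation}
\end{lemma}
\begin{proof}
We follow \cite{DR}. Put $\psi=r^{\frac{n-1}2}\phi$, $\pa_\pm=\pa_t\pm\pa_r$ and $e=|\nabla_\omega\psi|^2+\frac{(n-1)(n-3)}4|\psi|^2$. Then
\[
 \pa_-(r^p|\pa_+\psi|^2)+\pa_+(r^{p-2}e)+pr^{p-1}|\pa_+\psi|^2+(2-p)r^{p-3}e=-2r^{p+\frac{n-1}2}\pa_+\psi\cdot\uBox\phi .
\]
Integrate over $\{0\leq t\leq T,\ u\leq\tau\}$, and apply the Cauchy--Schwarz inequality on each cone $u=\mathrm{const}$. Since $\la u\ra^{-\beta'}\in L^2(du)$, we get
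\[
 \sup_\tau\int_{u=\tau}r^p|\pa_+\psi|^2\,dr\,d\omega+\|r^{\frac{p-1}2}\bar D\phi\|_{L^2}^2\lesssim\mathcal A_{\beta'}^2 .
\]
As $p>1$, integrating $\pa_+\psi$ along the cones gives the bound on spheres.

Let $2\beta''=(2\beta'-1)\frac{p+2\delta}{p-1}$. By \eqref{EqPar}, $\beta''<\beta'$. Distinguishing whether or not $r^{p-1}\geq\la u\ra^{2\beta'-1}$, one finds $\la u\ra^{2\beta'-1}\leq r^{p-1}+\la u\ra^{2\beta''}r^{-1-2\delta}$. Hence
\begin{equation}\label{EqFlux}
 \|\la u\ra^{\beta'-1/2}\bar D\phi\|_{L^2}\lesssim\|r^{\frac{p-1}2}\bar D\phi\|_{L^2}+\|\phi\|_{0,\beta''}.
\end{equation}
Integrate the squares of \eqref{EqLEin} and \eqref{EqLEout} against $\tau^{2\beta'-1}d\tau$. This gives $\|\phi\|_{0,\beta'}\lesssim\mathcal A_{\beta'}+\|\phi\|_{0,\beta''}$, and the last term is absorbed by interpolation with \eqref{EqLE}. The second estimate in \eqref{Eqrp} follows from \eqref{EqFlux} with $\beta'=\beta$, on choosing $\beta_1\geq\beta''$.
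\end{proof}

\section{High frequency estimates on dynamical backgrounds}\label{SH}

We state the estimate for the differentiated equation, so that it applies to the nonlinear problem. It is essential that $N$ below does not depend on $m$. We tacitly divide $P$ by a function so that the coefficient of $\pa_t^2$ is $-1$, and we write $P^{(2)}$ for its second order part. All results of this section also hold with $\Box$ in place of $L$.

\begin{prop}\label{PropHF}
There exist $N$ and an even $m_0$ such that for every even $m\geq m_0$ and every $C_0$, the following holds when $\eps$ is small. Let $P$ be an $\eps$-perturbation of $L$ of order $N$. Suppose that for all spatial multi-indices $I$ with $|I|=m$,
\begin{equation}\label{EqComm}
 P\pa^Iw+\sum_iI_i(\pa_iP^{(2)})\pa^{I-e_i}w+\sum_{|I'|=m}c_{II'}\pa^{I'}w=f_I .
\end{equation}
Here $\pa^{I'}$ contains at most one time derivative, and the real matrices $c_{II'}$ and their derivatives of order $\leq N$ are bounded by $C_0r^{-5/4}$. Then
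\begin{equation}\label{EqHF}
 \sum_I\|\pa^Iw\|_0\lesssim\|\pa w(0)\|_{H^{m+1}}+\sum_I\|f_I\|_1^*+\|w\|_{m-1}.
\end{equation}
\end{prop}

We first construct the unstable manifold of the perturbed flow. Below, $\lambda_\pm$ and $\sfH$ refer to $P$. All symbols are controlled, uniformly in $t$, in a number of seminorms which tends to infinity with $N$.

\begin{lemma}\label{LemmaUnst}
For $s_0$ small, and then $\eps$ small, there is a function $Y(t,s,\mathsf z)=O(\eps)$ on $\{|s|\leq5s_0\}$ such that $\varphi=\xi_s-(F_0+Y)|\eta|$ satisfies
\[
 \sfH\varphi=-\nu_1\varphi,\qquad\nu_1=\nu+O(|s|+|y|+\eps),
\]
near $\Gamma$, with $\nu_1$ homogeneous of degree $0$.
\end{lemma}
\begin{proof}
In the variables $(s,y,\mathsf z)$, the flow is an $O(\eps)$ perturbation of \eqref{EqFlow}. The graph $y=Y$ is invariant if
\[
 \mathcal WY=\dot y,\qquad\mathcal W=\pa_t+\dot s\,\pa_s+\dot{\mathsf z}\cdot\pa_{\mathsf z},
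\]
where $\dot s,\dot y,\dot{\mathsf z}$ are evaluated at $y=Y$. We solve this with $Y=0$ at $t=0$. While $Y$ is small, the characteristics exit through $|s|=5s_0$, so no boundary condition is needed.

The lifts $\Omega$ of the rotations span the tangent bundle of $S^*\Sph^{n-1}$ and commute with $Z_0$. Therefore $Y_{jI}=\pa_s^j\Omega^IY$, for $j+|I|\leq N-1$, satisfies
\[
 \bigl(\mathcal W+(j+1)(\nu+O(s_0))\bigr)Y_{jI}=O\Bigl(\sum_{j'<j}\ \sum_{|I'|\leq N-1-j'}|Y_{j'I'}|\Bigr)+O\bigl(\eps+\|Y\|_{C^{N-1}}^2\bigr).
\]
The damping is at least $\nu/2$. Integration along characteristics and induction on $j$ give $\sup_t\|Y\|_{C^{N-1}}\lesssim\eps+\sup_t\|Y\|^2_{C^{N-1}}$. So $Y$ exists on $[0,T]$ and is $O(\eps)$. The equation bounds its time derivatives.

Since $\sfH\varphi$ vanishes on $\varphi=0$, we can divide it by $\varphi$. The value of $\nu_1$ is read off from \eqref{EqFlow}.
\end{proof}

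\begin{proof}[Proof of Proposition~\ref{PropHF}]
We may assume that $w$ is real. Pseudodifferential operators act in $x$, with $t$ as a parameter, and $\Op$ is the Weyl quantization. Only operators of order between $-3$ and $3$ occur; this is why $N$ is independent of $m$. Only finitely many cutoffs are used, and $\eps$ is chosen after them.

\pfstep{Reduction to a first order equation.} Fix $r_-<r_1<r_2<r_H$. Let $\chi_0$ vanish near $r_-$ and equal $1$ near $r\geq r_1$, and extend the coefficients of $P$ to $\R^n$. Let $\psi(\xi)$ vanish for $|\xi|\leq1$ and equal $1$ for $|\xi|\geq2$. Put $\Phi=\psi(D)\Delta^{m/2}(\chi_0w)$.

Take the linear combination of \eqref{EqComm} which corresponds to $\Delta^{m/2}$, and express its second and third terms through $\Phi$. This gives an equation $(P+P')\Phi=f'$, where $P'$ has order $1$ and contains at most one $\pa_t$. Its principal symbol is scalar, and is the one produced by conjugating $P$ with $|D|^m$. Since $\lambda_+\neq\lambda_-$, we can factor
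\[
 P+P'=-(\pa_t+i\Op(\lambda_+)+B)(\pa_t+i\Op(\lambda_-)+B_-)+B_{-1}
\]
on frequencies $|\xi|\geq1$. Here $B,B_-$ have order $0$, $B_{-1}$ has order $-1$, and their symbols are $O(r^{-5/4})$. Thus $W=(\pa_t+i\Op(\lambda_-)+B_-)\Phi$ solves
\begin{equation}\label{EqHalf}
 (\pa_t+i\Op(\lambda_+)+B)W=f,
\end{equation}
and $\|r^{1/2+\delta}f\|_{L^2H^1(r\geq r_1)}$ is bounded by the right hand side of \eqref{EqHF}. The commutators with $\chi_0$ contribute only smoothing errors in $r\geq r_1$. Let $\sfR$ be the sum of the right hand side of \eqref{EqHF} and $\|\la r\ra^{-1/2-\delta}W\|_{L^2H^{-1/2}}$.

For $P=L$, the principal symbol of $B$ is
\begin{equation}\label{Eqb}
 \mathsf b=(H_Gt)^{-1}A^\kappa\zeta_\kappa-m\sfH\log|\xi|+\sfH\log e_0 ,
\end{equation}
where $e_0$ is a product of powers of $\lambda_+-\lambda_-$ and $|g_0|^{1/2}|g_0^{tt}|$. To see this, note that after conjugation by the square root of the latter function, the normalized operator $\Box$ is symmetric. Its factorization then produces only a multiple of $\sfH\log(\lambda_+-\lambda_-)$. By spherical symmetry, the last two terms of \eqref{Eqb} vanish on $\Gamma$.

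\pfstep{The commutator argument.} Call a conic set \emph{controlled at order $j$} if $\|r^{-1/2-\delta}\Op(a)W\|_{L^2}\lesssim\sfR$ for symbols $a$ of order $j$ supported in it. Everything is controlled at order $-\frac12$. For a real scalar symbol $a$ of order $j\leq1$, supported in $r>r_1$, equation \eqref{EqHalf} gives
\begin{equation}\label{EqEn}
 \frac d{dt}\|\Op(a)W\|^2=\la\Op(\sfH a^2-2a^2\Re\mathsf b)W,W\ra+2\Re\la\Op(a)f,\Op(a)W\ra+\ldots
\end{equation}
The omitted terms have order $2j-1$ and symbols $O(r^{-1-2\delta})$. Modulo order $-1$, they are microsupported on $\operatorname{supp}a$.

Suppose that $\sfH a^2-2a^2\Re\mathsf b\leq-cr^{-1-2\delta}a^2$ outside a set controlled at order $j$, and that a neighborhood of $\operatorname{supp}a$ is controlled at order $j-\frac12$. Then integration of \eqref{EqEn} in $t$ shows that $\{a\neq0\}$ is controlled at order $j$. As usual, cutoffs are chosen so that their derivatives contribute negative squares of symbols.

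\pfstep{Rays which do not come from the trapped set.} Let $\mathcal U$ be the set of points over $r>r_1$ whose backward $g_0$-trajectory does not tend to $\Gamma$. We claim that compact subsets of $\mathcal U$, modulo dilations, are controlled at order $1$, and that so is the set $x\cdot\xi\leq-c|x||\xi|$, $r\gg1$. We use induction on $j=0,\frac12,1$, shrinking the cutoffs at each step.

Near $\cR$, take $a=|\xi|^j\chi_1(e_\cR)$ with $\chi_1$ decreasing. By \eqref{EqRed} and \eqref{Eqb}, the required inequality holds everywhere if $m_0$ is large. This is the radial point estimate of \cite{Vasy}.

Near infinity, as in \cite{VZ}, put $\iota=x\cdot\xi/|x||\xi|$ and take $a=|\xi|^j\chi_2(r)\chi_3(\iota)\exp(-r^{-2\delta})$. Here $\chi_2$ is increasing and supported in $r\gg1$, and $\chi_3$ is decreasing, supported in $\iota<0$ and constant near $-1$. We have $\sfH r=\iota+O(r^{-5/4})$ and $\sfH\iota=(1-\iota^2)/r+O(r^{-5/4})$, so both cutoffs contribute the right sign. The exponential contributes $-cr^{-1-2\delta}a^2$, which dominates the remaining terms $O(r^{-5/4})a^2$.

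By \S\ref{SsFlow}, every point of $\mathcal U$ is reached from one of these two regions in finite time. The usual commutant for propagation of regularity completes the induction.

\pfstep{The trapped set.} By Lemma~\ref{LemmaSub} and \eqref{Eqb}, we may apply an elliptic matrix operator of order $0$ to $W$ and thereby arrange $\Re\mathsf b\geq-\nu/10$ near $\Gamma$. Let $\chi_*$ be even, decreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $(-\frac32,\frac32)$. Fix $y_0\ll s_0\ll1$, and let $\Xi_j$ have symbol $\chi_*(s/js_0)\chi_*(y/jy_0)$ for $j=1,2,3$. The factor depending on $s$ decreases along the flow. The derivative of the other factor is supported in $\{y\neq0\}\subset\mathcal U$. In this step, norms are in $L^2_{t,x}$.

Let $\Theta=D_s-\Op_\omega((F_0+Y)|\eta|)$ be the quantization of $\varphi$ from Lemma~\ref{LemmaUnst}. Near $\Gamma$, where $\eta\neq0$, it is a scalar pseudodifferential operator of order $1$, and there
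\[
 (\pa_t+i\Op(\lambda_+)+B+\Op(\nu_1))\Theta W=\Theta f+B'W,
\]
with $B'$ of order $0$. This equation is strictly damped. Apply \eqref{EqEn} to it, first with $|\eta|^{-1/2}$ times the symbol of $\Xi_2$, and then with the symbol of $\Xi_1$. Since $\mathcal U$ is controlled at order $1$, we obtain
\[
 \|\Xi_1\Theta W\|\lesssim\|\Xi_3W\|+\sfR .
\]
The tangential part of $\Theta$ has a real principal symbol. Thus, for each $t$,
\[
 \bigl|\pa_s\|\Xi_1W\|^2_{L^2_\omega}\bigr|\lesssim\|\Theta\Xi_1W\|^2_{L^2_\omega}+\|\Xi_1W\|^2_{L^2_\omega}.
\]
Integrate in $s$ and $t$. For every $\varsigma>0$ we find
\begin{equation}\label{EqTrap1}
 \|1_{|s|\leq2\varsigma}\Xi_1W\|^2\leq C\varsigma\bigl(\|\Xi_3W\|^2+\sfR^2\bigr),
\end{equation}
where $C$ is independent of $\varsigma$ and $\eps$.

Next apply \eqref{EqEn} to $W$, with
\[
 a^2=(s^2+\varsigma^2/4)^{-1/4}\chi_*(s/3s_0)^2\chi_*(y/\varsigma^2)^2,\qquad\eps\ll\varsigma^2.
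\]
On the part $|s|\geq\varsigma$ of its support we have $s\dot s\geq\frac56\nu s^2$. There the logarithmic derivative of the first factor is at most $-\nu/3$, which dominates $-2\Re\mathsf b\leq\nu/5$. On the part $|s|\leq\varsigma$, the first factor and its derivative along $\sfH$ are $O(\varsigma^{-1/2})$. The set $|y|\geq\varsigma^2$ is controlled. Hence
\begin{equation}\label{EqTrap2}
 \|\Xi_3W\|^2\leq C\varsigma^{-1/2}\|1_{|s|\leq2\varsigma}\Xi_1W\|^2+C_\varsigma\sfR^2 .
\end{equation}
For small $\varsigma$, \eqref{EqTrap1} and \eqref{EqTrap2} give $\|\Xi_3W\|\lesssim\sfR$.

\pfstep{Conclusion.} Propagation from $\Gamma$ now controls all of phase space over $\{r_2\leq r\leq R\}$ at order $0$. Since $w$ is real, $W-\overline W$ is an elliptic first order operator applied to $\Phi$. So $\pa\pa^Iw$ is bounded by $\sfR$ in this region.

For $r\geq R$, apply \eqref{EqLE} to a cutoff of $\pa^Iw$. The second term of \eqref{EqComm} is small there, and the third is bounded by $\|w\|_{m-1}$. For $r\leq r_2$, the covector $dr$ is timelike and $r$ decreases to the future. The energy estimate with weight $e^{Cr}$ then propagates the bound to $r=r_-$.

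Finally, interpolation bounds the $H^{-1/2}$ norm in $\sfR$ by a small multiple of the left hand side of \eqref{EqHF}, plus a multiple of $\|w\|_{m-1}$.
\end{proof}

\begin{cor}\label{CorHF}
Let $m\geq m_0$ be even, and let $P$ be a sufficiently small perturbation of $L$ of order $N+m+2$. There is $R\geq3R_0$ such that, if $w$ vanishes for $t\leq0$,
\begin{equation}\label{EqCorHF}
 \|w\|_m\lesssim\|Pw\|^*_{m+1}+\|w\|_{L^2(r\leq R)}.
\end{equation}
\end{cor}
\begin{proof}
The Leibniz rule gives \eqref{EqComm} with $\|f_I\|^*_1\lesssim\|Pw\|^*_{m+1}+\|w\|_{m-1}$. The equation expresses higher time derivatives through spatial ones, so $\|w\|_m$ obeys the same bound. Now interpolate $\|w\|_{m-1}$ between $\|w\|_m$ and $\|w\|_0$. By \eqref{EqLE}, $\|w\|_0\lesssim\|Pw\|_0^*+\|w\|_{H^1(r\leq R)}$. A second interpolation finishes the proof.
\end{proof}

\section{Structure of the resolvent near zero energy}\label{SR}

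Write $\hat L(\sigma)=e^{i\sigma t}Le^{-i\sigma t}$. For $\Im\sigma>0$ it is elliptic in $r>r_H$, uniformly up to infinity. By the Fredholm theory of \cite{Vasy}, see also \cite[\S4]{HHV}, its inverse is therefore meromorphic in $\Im\sigma>0$, with poles only at the frequencies of modes. By Proposition~\ref{PropModes} there are no poles. The inverse maps $C_c^\infty(X)$ to rapidly decaying tensors.

We also recall from \cite{Vasy} that, for $m_0$ large and $\Im\sigma\geq0$, an element of $\ker\hat L(\sigma)$ which lies in $H^{m_0}$ near $r\leq r_H$ is smooth. The same facts hold for $\Box$.

We shall twice use the following consequence of Proposition~\ref{PropModes} and \eqref{EqqIso}. If $h\in\cS^j$ with $j<0$, and $v\in\mathbb C^n$, then
\begin{equation}\label{EqRigid}
 L(h+tv\cdot z)=0,\quad q(h+tv\cdot z)=0\qquad\Longrightarrow\qquad v=0,\quad h\in\cK_0 .
\end{equation}
Indeed, after adding a boost mode we have a decaying stationary solution. Each of its spherical harmonic components lies in $\cK$, and hence so does $h+tv\cdot z$.

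\begin{prop}\label{PropRes}
Let $H$ vanish for $t\leq0$, and put $c(t)=\ell(\pa_tH(t))$. For every $R'$,
\begin{equation}\label{EqRes}
 \|\pa_tH-c\cdot z\|_{H^1(r\leq R')}+\|\dot c\|_{H^1}\leq C_{R'}\|LH\|^*_{m_0+2}.
\end{equation}
\end{prop}
\begin{proof}
Let $|\cdot|_m$ and $|\cdot|^*_m$ be the norms on $X$ obtained from $\|\cdot\|_m$ and $\|\cdot\|_m^*$ by replacing $\pa_t$ with $\sigma$. Apply Corollary~\ref{CorHF} to $e^{-i\sigma t}w(x)$ on $[-T,0]$, cut off near $t=-T$, and let $T\to\infty$. This gives
\begin{equation}\label{EqStar}
 |w|_{m_0}\lesssim|\hat L(\sigma)w|^*_{m_0+1}+\|w\|_{L^2(r\leq R)},\qquad w\in r^{-1/2-\delta}H^\infty,
\end{equation}
uniformly in $\Im\sigma>0$. Note that $\cS^{1-n}\subset r^{-1/2-\delta}H^\infty$, since $n\geq4$.

For $f\in C_c^\infty(X)$, write $\hat L(\sigma)^{-1}f=h+\mathsf x\cdot z$ with $\ell(h)=0$, and put $v=-i\sigma\mathsf x$. For large $|\sigma|$, the last term of \eqref{EqStar} is absorbed, and $|\hat L(\sigma)^{-1}f|_{m_0}\lesssim|f|^*_{m_0+1}$. For bounded $\sigma$ we claim that
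\begin{equation}\label{EqPole}
 |\sigma|\bigl(|h|_{m_0}+|v|\bigr)\lesssim|f|^*_{m_0+2}.
\end{equation}
These two bounds imply \eqref{EqRes}. To see this, extend $LH$ beyond $t=T$, approximate it by compactly supported tensors, apply Plancherel's theorem on $\Im\sigma=\gamma$, and let $\gamma\searrow0$.

We have $|\hat L(\sigma)z|^*_{m_0+1}\lesssim|\sigma|$. So \eqref{EqStar} bounds $|h|_{m_0}$ by $|f|^*_{m_0+1}+|v|+\|h\|_{L^2(r\leq R)}$. If \eqref{EqPole} fails, there is thus a sequence with
\[
 \|h_j\|_{L^2(r\leq R)}+|v_j|=1,\qquad|h_j|_{m_0}\lesssim1,\qquad|f_j|^*_{m_0+2}=o(|\sigma_j|).
\]
Pass to limits $\sigma_j\to\sigma$, $v_j\to v$, and $h_j\to h$ weakly. Then $(h,v)\neq0$ and $\ell(h)=0$.

\pfstep{The case $\sigma\neq0$.} The tensors $w_j=h_j+\mathsf x_j\cdot z$ converge weakly to some $w\neq0$ in $\ker\hat L(\sigma)$. If $\Im\sigma>0$, then $|w|_0<\infty$ excludes an incoming term in \eqref{EqInOut}. If $\sigma$ is real, note that $(\Delta+\sigma_j^2)(\chi w_j)$ is bounded in $r^{-1/2-\delta}L^2$. By the limiting absorption principle for $\Delta$, the limit satisfies Sommerfeld's radiation condition. In both cases the spherical harmonic components of $w$ are modes, contradicting Proposition~\ref{PropModes}.

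If $\sigma=0$, a limit in $r^{3/2+\delta}L^2$ is a decaying symbol, by elliptic estimates on dyadic annuli. The same compactness argument for $\Box$, which has no modes at all, therefore shows
\begin{equation}\label{EqScalar}
 |\phi|_{m_0}\lesssim|\hat\Box(\sigma)\phi|^*_{m_0+1}\qquad(\Im\sigma>0).
\end{equation}

\pfstep{The case $\sigma=0$.} Now $L(h+tv\cdot z)=0$. Let $H_j=e^{-i\sigma_jt}w_j$. By \eqref{EqId} and \eqref{EqScalar}, $|\mathsf CH_j|_{m_0}=o(|\sigma_j|)$ at $t=0$. By \eqref{EqP}, the same bound holds for $D_{g_0}\Ric(H_j)$ in $r^{1/2+\delta}L^2$. The second formula in \eqref{Eqq} now gives $q(H_j)(0)\to0$.

Since $q(z_i)=0$, we can compute $q(H_j)(0)$ from the Cauchy data $(h_j,\,v_j\cdot z-i\sigma_jh_j)$. The coefficients $\mathsf k_1\in r^{-1/2-\delta}L^2$ and $\mathsf k_0\in r^{-3/2-\delta}L^2$ allow us to pass to the weak limit. So $q(h+tv\cdot z)=0$. By \eqref{EqRigid} and $\ell(h)=0$, we get $(h,v)=0$, a contradiction.
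\end{proof}

To recover a solution from its time derivative, we use the charges. At a fixed time, put
\[
 \|H\|_\flat=\int r^{1-n+\delta}\bigl(|\pa H|+r^{-1}|H|\bigr)\,dx .
\]
For $\beta'\in\{0,\beta\}$ we have $\int_1^\infty\la u\ra^{-2\beta'}r^{2-n+4\delta}dr\lesssim\la t\ra^{-2\beta'}$, because $n\geq4$ and $\beta<1-2\delta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{EqFlat}
 \bigl\|\la t\ra^{\beta'}\|H\|_\flat\bigr\|_{L^2_t}\lesssim\|H\|_{0,\beta'}.
\end{equation}

\begin{lemma}\label{LemmaFixed}
For every $\kappa>0$ there are $C$ and $R'$ such that, for all $H$ and $v\in\R^n$, at any fixed time,
\begin{align*}
 \|H\|_{L^2(r\leq R)}+|v|\leq{}&\kappa\bigl(\|H\|_\flat+\|H\|_{H^{m_0}(r\leq R)}\bigr)+C\bigl(|q(H)|+|\ell(H)-3v|\bigr)\\
 &+C\bigl(\|\pa_tH-v\cdot z\|_{H^1(r\leq R')}+\|(\pa_t^2H,LH)\|_{L^2(r\leq R')}\bigr).
\end{align*}
\end{lemma}
\begin{proof}
Otherwise, take counterexamples at $t=0$ with $C=R'=j$ and left hand side $1$. A subsequence of $(H_j|_{t=0},v_j)$ converges, locally in $L^1$ and in $L^2(r\leq R)$, to some $(h,v)\neq0$. The limit satisfies $L(h+tv\cdot z)=0$ and $\ell(h)=3v$. Since $\int r^{-n+\delta}|h|\,dx<\infty$, elliptic estimates give $h\in\cS^{-\delta}$. The factor $r^\delta$ in $\|\cdot\|_\flat$ makes the tails of the integrals $q(H_j)$ uniformly small, so $q(h+tv\cdot z)=0$. By \eqref{EqRigid}, $v=0$ and $h\in\cK_0$. Then $\ell(h)=0$ forces $h=0$, a contradiction.
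\end{proof}

\section{Decay estimates}\label{SD}

Fix an even integer $M\geq m_0+j_0+n+4+n/\delta$, put $N_1=N+M+8$, and let $K\gg N_1$ be even. Let $g$ solve $\Ric(g)=0$, $\Ups(g)=0$ on $[0,T]\times X$. We assume that, for some $b$ near $b_0$,
\begin{equation}\label{EqInit}
 |\pa^I(g-g_b)|\leq\eps r^{-\frac{n-1}2-\alpha-|I|},\qquad|I|\leq K+3,\quad0\leq t\leq2,
\end{equation}
and that the same bounds hold on $[0,T]$ with some finite constant.

\subsection{Modulation}

Let $\theta(t)$ be smooth, equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$. Define the position $\bfd(t)$ and the velocity $v=\dot\bfd$ of the black hole by
\begin{equation}\label{EqMod}
 \cD v=\theta(t)\,\ell\bigl(g(t)-g_b(\cdot-\bfd(t))\bigr),\qquad\cD=\pa_t^2+3\pa_t+3,\qquad\bfd|_{t\leq0}=0 .
\end{equation}
Both $\cD$ and $\pa_t\cD+1=(\pa_t+1)^3$ have exponentially decaying forward fundamental solutions. Write
\[
 g=\bar g+h,\qquad\bar g(t,x)=g_b(x-\bfd(u)).
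\]
Since $u=t$ on the support of $\ell$, equation \eqref{EqMod} reads $\cD v=\theta\ell(h)$. Therefore
\begin{equation}\label{Eqv}
 \|\la t\ra^{\beta'}v\|_{H^{m+3}}\lesssim\|h\|_{m,\beta'},\qquad m\leq K,\quad0\leq\beta'\leq\beta .
\end{equation}
The bootstrap norm is
\[
 \cN=\|h\|_K+\|h\|_{M,\beta}+\sum_{|I|\leq N_1}\sup_{t,r}r^{3/2-\delta}\|\pa^Ih\|_{H^n(\Sph^{n-1})}.
\]
As $\beta>\frac12$, \eqref{Eqv} gives $|\bfd|\lesssim\cN$.

For each $t_0$, put $H=g-g_b(\cdot-\bfd(t_0))$. Let $Q(t_0)$ be the charge $q_b(H)(t_0)$, computed with background and coefficients translated by $\bfd(t_0)$. We always evaluate $H$ and its derivatives at $t=t_0$, and regard the results as functions on $[0,T]\times X$.

\begin{thm}\label{ThmApriori}
Suppose that $\cN\leq\eps_1$, where $\eps\leq\eps_1$ and $\eps_*=\eps_1+|b-b_0|$ is sufficiently small. Then
\begin{equation}\label{EqQ}
 |Q(t)-Q(T)|\lesssim\eps_1^2\la t\ra^{-2\beta}.
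\end{equation}
If in addition $Q(T)=0$, then $\cN+\sup r^{\frac{n-1}2}|h|\lesssim\eps':=\eps+\eps_1^2$.
\end{thm}

The proof occupies the rest of this section. We first derive the equation for $h$. Since $\cP(\bar g)$ vanishes for constant $\bfd$,
\[
 \cP(\bar g)=Ev:=E_0v(u)+E_1\dot v(u).
\]
The coefficients $E_0,E_1$ are smooth functions of $(b,\bfd(u),v(u))$ with values in $\cS^{-n}$. This decay uses $\pa^2u=O(r^{-1})$ and $\bar g^{-1}(du,du)=O(r^{2-n})$, and is the reason for modulating in retarded time. At $(b_0,0,0)$, the operator $E$ is $v\mapsto L(\bfd(u)\cdot z)$. Subtracting $\cP(\bar g)$ from $\cP(g)=0$ gives
\begin{equation}\label{Eqh}
 Ph+Ev=0,\qquad P=g^{\kappa\lambda}\pa_\kappa\pa_\lambda+O(|\pa\bar g|+|\pa h|)\pa+O(|\pa^2\bar g|+|\pa\bar g|^2).
\end{equation}
We regard $P$ and $E$ as linear operators. By assumption, $P$ is an $O(\eps_*)$-perturbation of $L$ of order $N_1-2$. Moreover, $f=\uBox(\chi h)$ has the form
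\begin{equation}\label{Eqf}
 f=O(r^{-3/2+\delta})\,(r^{-1}h,\pa h,\pa^2h)+O(r^{-n})\,(v,\dot v)(u).
\end{equation}
These bounds hold in $H^n(\Sph^{n-1})$ for the coefficients and their derivatives of order $\leq N_1-2$. By \eqref{EqPar}, $r^{p/2}r^{-3/2+\delta}\lesssim r^{-1/2-2\delta}$.

\subsection{The charges}

The functions $r^{-1}|H-h|$ and $|\pa^I(H-h)|$, $1\leq|I|\leq M+1$, are bounded by a multiple of
\[
 r^{-n}\int_u^t|v|+r^{1-n}\sum_{j\leq M}|v^{(j)}(u)|.
\]
For fixed $x$, the $L^2_t$ norm of $\la u\ra^{\beta'}$ times this is $\lesssim r^{1-n+\beta'}\|\la t\ra^{\beta'}v\|_{H^M}$. Hence
\begin{equation}\label{EqHh}
 \|H\|_{M,\beta'}\lesssim\|h\|_{M,\beta'}\quad(\beta'=0,\beta),\qquad|H|\lesssim\eps_1r^{-3/2+\delta}.
\end{equation}

Both $g$ and the translate of $g_b$ are Ricci flat, so the linearized Ricci tensor of $H$ is quadratic in $H$. Differentiating $Q$ with respect to the position gives a term $O(\|H\|_\flat)$ and the term $q_b(\pa_ig_b)$, which vanishes by \eqref{EqqIso}. Thus \eqref{Eqq} implies
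\[
 |\dot Q|\lesssim\int r^{1-n}\bigl(|H||\pa^2H|+|\pa H|^2+r^{-2}|H|^2\bigr)\,dx+|v|\,\|H\|_\flat .
\]
Let $\mathcal G(t)$ be the $L^2_x$ norm of $\la u\ra^\beta r^{-1/2-\delta}(r^{-1}H,\pa H,\pa^2H)$, plus $\la t\ra^\beta|v|$. Then $\|\mathcal G\|_{L^2}\lesssim\eps_1$. All terms above are $\lesssim\la t\ra^{-2\beta}\mathcal G^2$, except for the first one in the region $r\geq t/2$. There we use the pointwise bound in \eqref{EqHh}, and obtain
\[
 \eps_1\mathcal G\,\|\la u\ra^{-\beta}r^{-n+2\delta}\|_{L^2(r\geq t/2)}\lesssim\eps_1\mathcal G\la t\ra^{-5/2+2\delta}.
\]
Integration from $t$ to $T$ proves \eqref{EqQ}. From now on $Q(T)=0$. Since $\beta>\frac12$,
\begin{equation}\label{EqQL2}
 \|\la t\ra^\beta Q\|_{L^2}\lesssim\eps_1^2 .
\end{equation}

\subsection{The top order estimate}

Divide \eqref{Eqh} by $|g^{tt}|$ and apply $\pa_x^I$ with $|I|=K$. Consider the terms in which a factor $h$ carries at least $K$ derivatives. Their other factors involve at most two derivatives of $g$. These terms form the left hand side of \eqref{EqComm}, with $m=K$, with the linearization at $g$ in the role of $P$, and with $C_0$ depending only on $K$.

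Apart from derivatives of $Ev/|g^{tt}|$, the remainder $f_I$ and its first derivatives are sums of products of at least two factors $\pa^jh$ or $\pa^j\bar g$. They contain at most $K+3$ derivatives in total, and at most $K$ on any factor $h$. By the Gagliardo--Nirenberg inequality and the pointwise part of $\cN$, on each unit cube
\[
 \|f_I\|_{H^1}\lesssim r^{-5/4}\bigl(\|\pa h\|_{H^{K-1}}+r^{-1}\|h\|_{L^2}\bigr)+r^{-n}\|v(u)\|_{H^{K+2}}.
\]
By \eqref{Eqv}, $\|f_I\|_1^*\lesssim\|h\|_{K-1}$. Apply Proposition~\ref{PropHF}, and recover higher time derivatives from the equation using the same product estimates. This gives $\|h\|_K\lesssim\eps+\|h\|_{K-1}$. By interpolation,
\begin{equation}\label{EqTop}
 \|h\|_K\lesssim\eps+\|h\|_0 .
\end{equation}

\subsection{Local energy decay}

\begin{lemma}\label{LemmaLin}
Let $w(t,x)$ and $\tilde v(t)$ vanish for $t\leq0$. Put $\mathcal F=\|Pw+E\tilde v\|^*_{M+1}+\|\cD\tilde v-\ell(w)\|_{H^M}$. Then
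\[
 \|w\|_M\lesssim\mathcal F+\|w\|_{L^2(r\leq R)},\qquad\|\pa_tw\|_{H^1(r\leq R')}+\|\pa_t\tilde v\|_{H^1}\leq C_{R'}\bigl(\mathcal F+\eps_*\|w\|_M\bigr).
\]
\end{lemma}
\begin{proof}
We have $\|E\tilde v\|^*_{M+1}\lesssim\|\tilde v\|_{H^{M+2}}\lesssim\mathcal F+\|w\|_{M-1}$. The first estimate thus follows from Corollary~\ref{CorHF}. Here the term $\|w\|_{M-1}$ is only needed over $r\leq R_0$, so it is removed by interpolation.

For the second, put $\tilde H=w+(\int_0^u\tilde v)\cdot z$. Then $\|L\tilde H\|^*_{m_0+2}\lesssim\mathcal F+\eps_*\|w\|_M$, and we apply Proposition~\ref{PropRes}. With $F=\cD\tilde v-\ell(w)$,
\[
 c=\ell(\pa_tw)+\tilde v=(\pa_t+1)^3\tilde v-\dot F .
\]
So the bound for $\dot c$ controls $\pa_t\tilde v$ in $H^4$, and hence $c-\tilde v$ in $H^1$. It remains to write
\[
 \pa_tw=(\pa_t\tilde H-c\cdot z)+(c-\tilde v(t))\cdot z+(\tilde v(t)-\tilde v(u))\cdot z.\qedhere
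\]
\end{proof}

For $\beta'\in\{0,\beta\}$, put
\begin{gather*}
 \cX=\|h\|_{M,\beta'},\qquad\cY=\|\la t\ra^{\beta'}h\|_{L^2(r\leq R)},\\
 \cZ=\|\la t\ra^{\beta'}\pa_th\|_{H^1(r\leq R')}+\|\la t\ra^{\beta'}\dot v\|_{H^1}.
\end{gather*}
Put also $\mathcal F_0=\eps$ and $\mathcal F_\beta=\eps+\|h\|_{M+3,\beta_1}$, with $\beta_1<\beta$ from Lemma~\ref{Lemmarp}.

\begin{lemma}\label{LemmaXYZ}
For $\beta'\in\{0,\beta\}$, we have $\cX\leq C(\mathcal F_{\beta'}+\cY)$ and $\cZ\leq C_{R'}(\mathcal F_{\beta'}+\eps_*\cX)$.
\end{lemma}
\begin{proof}
For $\beta'=0$, apply Lemma~\ref{LemmaLin} to $(\theta(t)h,v)$. The errors are supported in $t\leq1$, and $\mathcal F\lesssim\eps$ by \eqref{EqInit}. Now let $\beta'=\beta$.

\pfstep{The region $u\geq1$.} Let $\tau\geq1$ and $\theta_\tau=\theta(u-\tau)$. Let $\psi$ be the forward solution of $\uBox\psi=\theta_\tau f$ on $[0,T]\times\R^n$, and put $\phi=\chi h-\psi$. Then $\psi$ is supported in $t-r\geq\tau$. So $\phi$ agrees with $\chi h$ to infinite order on the cone $t-r=\tau$, and $\uBox\phi=(1-\theta_\tau)f$. By \eqref{EqLEin} and \eqref{Eqf}, $\|\phi\|_{M+2;\{t-r\geq\tau\}}\lesssim e(\tau)$, where
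\[
 e(\tau)=\sum_{|I|\leq M+2}\|\bar D\pa^I(\chi h)\|_{L^2(t-r=\tau)}+\|h\|_{M+3;\{\tau\leq u\leq\tau+1\}}+\|v\|_{H^{M+3}(\tau,\tau+1)}.
\]
Define $\tilde v=\theta(\cdot-\tau)v$ and
\[
 w=\chi\psi+(1-\chi^2)\theta_\tau h=h-\chi\phi-(1-\chi^2)(1-\theta_\tau)h .
\]
The first expression shows that $w=0$ for $u\leq\tau$. The second shows that, in $u\geq\tau$, the tensor $Pw+E\tilde v$ equals $-(P\chi-\chi\uBox)\phi$ up to terms supported in $u\leq\tau+1$. The operator $P\chi-\chi\uBox$ has coefficients $O(r^{-5/4})$, and $O(r^{-9/4})$ at order $0$. Also $\cD\tilde v-\ell(w)=[\cD,\theta(\cdot-\tau)]v$. Altogether,
\[
 \mathcal F+\|h-w\|_{M;\{u\geq\tau\}}\lesssim e(\tau).
\]
Thus the two estimates of Lemma~\ref{LemmaLin} hold for $(h,v)$ on $\{u\geq\tau\}$, with $e(\tau)$ in place of $\mathcal F$.

Integrate their squares against $\tau^{2\beta-1}d\tau$. Apply the second estimate in \eqref{Eqrp} to $\pa^I(\chi h)$, and use \eqref{Eqf} and \eqref{Eqv}. The initial terms are $O(\eps)$ since $p<1+2\alpha$. This yields $\int_1^\infty\tau^{2\beta-1}e(\tau)^2d\tau\lesssim\mathcal F_\beta^2$, as required.

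\pfstep{The remaining regions.} The region $|u|\leq2$ is bounded directly by $\mathcal F_\beta$. On $u\leq-\tau$ we have $r\geq\tau$. So \eqref{EqLEout} and \eqref{Eqf} give
\[
 \|\chi h\|_{M;\{u\leq-\tau\}}\lesssim\eps\tau^{-p/2}+\tau^{-1/4}\|h\|_{M+1;\{u\leq-\tau\}}.
\]
Integrate the square against $\tau^{2\beta-1}d\tau$, and use $2\beta<p$ and $\beta-\frac14<\beta_1$.
\end{proof}

Now apply Lemma~\ref{LemmaFixed} to $(H,v(t))$ at each time. We have $q(H)=Q+O(\eps_*\|H\|_\flat)$ and $\ell(H)-3v=\ddot v+3\dot v+(1-\theta)\ell(h)$. On $r\leq R'$, we have $LH=O(\eps_*)(H,\pa H,\pa^2H)$ and
\[
 \pa_tH-v(t)\cdot z=\pa_th+(v(u)-v(t))\cdot z+O(\eps_*)v(u).
\]
Differentiating $\pa_tH$ once more gives $\pa_t^2H=\pa_t^2h+O(|\dot v(u)|+\eps_*|v(u)|)$. Moreover, $|h-H|\lesssim\int_u^t|v|$. Take the $L^2_t$ norm with weight $\la t\ra^{\beta'}$, and use \eqref{EqFlat}, \eqref{EqHh} and \eqref{EqQL2}. We find
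\[
 \cY\leq C\kappa\cX+C_\kappa(\eps'+\cZ+\eps_*\cX),\qquad R'=R'(\kappa).
\]
Choose first $\kappa$ and then $\eps_*$ small. With Lemma~\ref{LemmaXYZ}, this gives
\[
 \|h\|_{M,\beta'}\lesssim\eps'+\mathcal F_{\beta'}.
\]
For $\beta'=0$ we conclude $\|h\|_M\lesssim\eps'$, and then $\|h\|_K\lesssim\eps'$ by \eqref{EqTop}.

For $\beta'=\beta$, put $\vartheta=1-\beta_1/\beta$. If $K\geq M+3/\vartheta$, interpolation on unit cubes gives $\|h\|_{M+3,\beta_1}\lesssim\|h\|_{M,\beta}^{1-\vartheta}\|h\|_K^\vartheta$. Hence
\begin{equation}\label{EqLED}
 \|h\|_K+\|h\|_{M,\beta}\lesssim\eps' .
\end{equation}

\subsection{Pointwise bounds}

The rotations $\Omega$ commute with $\uBox$ and annihilate $u$ and $\chi$. Put $\cX_\Omega=\sum_{|I|\leq n}\|\Omega^Ih\|_{0,\beta}$. Apply the first estimate in \eqref{Eqrp} to $\Omega^I(\chi h)$. Use \eqref{Eqf}, \eqref{EqLED}, and the fact that $H^n(\Sph^{n-1})$ is an algebra. This gives
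\[
 \cX_\Omega+\sup_{t,r}r^{\frac{n-1}2}\|h\|_{H^n(\Sph^{n-1})}\lesssim\eps'+\sum_{|I|\leq n}\bigl\|\la u\ra^\beta r^{-1/2-2\delta}(r^{-1},\pa,\pa^2)\Omega^Ih\bigr\|_{L^2}.
\]
Each rotation costs one derivative and one power of $r$. Interpolate on unit cubes with $\vartheta=\delta/n$, which is possible since $M\geq n+1/\vartheta$. The loss $r^{n\vartheta}$ is paid for by the extra factor $r^{-\delta}$. So the last sum is $\lesssim\cX_\Omega^{1-\vartheta}\|h\|_{M,\beta}^\vartheta$, and therefore
\[
 \sup_{t,r}r^{\frac{n-1}2}\|h\|_{H^n(\Sph^{n-1})}\lesssim\eps' .
\]

Consider finally the product of a unit time interval with a shell of radius $r$ and unit thickness. There, for $|I|\leq n$, the tensor $\Omega^Ih$ is $O(\eps')$ in $L^2$ and $O(\eps'r^{n+2})$ in $H^{K-n}$. For large $K$, it is thus $O(\eps'r^\delta)$ in $H^{N_1+2}$. Restricting to spheres bounds the last term of $\cN$ by $\eps'$, since $n\geq4$. This completes the proof of Theorem~\ref{ThmApriori}.\qed

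\section{Proof of nonlinear stability}\label{SPf}

\begin{proof}[Proof of Theorem~\ref{ThmI}]
\pfstep{The local solution.} Complete $(\gamma,k)$ to Cauchy data for \eqref{EqP} in the usual way. The lapse and shift are those of $g_{b_1}$, and their time derivatives are determined by $\Ups=0$ on $\Sigma$. By the constraint equations and the Bianchi identity, the solution $g'$ of $\cP(g')=0$ satisfies $\Ups(g')=0$ and $\Ric(g')=0$. No boundary condition is needed, since the inner boundary is spacelike.

On an annulus $r\sim\lambda\gg1$, rescale $(t,x)$ by $\lambda$. The rescaled $g_{b_1}$ is close to $\ug$, and the perturbation has size $\eps\lambda^{-\frac{n-1}2-\alpha}$. By local existence and uniqueness, $g'$ exists on
\[
 \{0\leq t\leq4,\ r\geq r_0\}\cup\{r\gg1,\ |t|\leq r/10\}.
\]
There, for large $K_*$, we have $|\pa^I(g'-g_{b_1})|\lesssim\eps r^{-\frac{n-1}2-\alpha-|I|}$ for $|I|\leq K+4$.

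\pfstep{The parameters.} Let $\bfp=(b,\bfc)$ range over the open ball $\mathcal B$ of radius $C_0\eps$ around $\bfp_1=(b_1,0)$. Let $g$ be the pullback of $g'$ by the boost with velocity $\bfc$. Temporarily translate $t$ by $1$, so that $[0,2]\times X$ lies in the domain of $g$. Continue $g$ to the future as a solution of $\cP(g)=0$ on $[0,T]\times X$. Since $\frac{n-1}2+\alpha\leq n-2$, \eqref{EqAsy} shows that \eqref{EqInit} holds with $C(1+C_0)\eps$ in place of $\eps$. By finite speed of propagation, such bounds hold for large $r$ on every slab on which $g$ exists.

Thus $\cN(\bfp,T)$ and $Q(\bfp,T)$ are defined whenever $g$ and $\bfd$ exist up to time $T$. They are continuous in $(\bfp,T)$, by Cauchy stability and dominated convergence. By \eqref{EqqIso},
\begin{equation}\label{EqQ0}
 Q(\bfp,0)=\mathsf A(\bfp-\bfp_1)+O(\eps+|\bfp-\bfp_1|^2).
\end{equation}
Here $\mathsf A$ is a square matrix with bounded inverse, and the implied constant is independent of $C_0$. Choose $C_0$ large, then $\eps_1=C_1\eps$ with $C_1\gg C_0$, and then $\eps_0$ small.

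\pfstep{The degree argument.} Let $\mathcal O\subset\mathcal B\times[2,\infty)$ be the relatively open set of $(\bfp,T)$ for which $g$ and $\bfd$ exist up to time $T$ and $\cN<\eps_1$. It contains $\mathcal B\times\{2\}$. By \eqref{EqQ} and \eqref{EqQ0}, the map $Q(\cdot,2)$ has degree $\pm1$ at $0$.

Suppose that $(\bfp,T)\in\mathcal O$ and $Q(\bfp,T)=0$. Theorem~\ref{ThmApriori} gives $\cN\leq\eps_1/2$ and $|Q(\bfp,0)|\lesssim\eps_1^2$. Hence $|\bfp-\bfp_1|\leq C_0\eps/2$ by \eqref{EqQ0}. The bound on $\cN$ controls $g$ in $C^{N_1}$, which suffices to continue the solution. So every limit of such zeros, with $T$ bounded, again lies in $\mathcal O$.

The zeros of $Q$ in $\mathcal O$ with $T\leq T_1$ therefore form a compact set. By homotopy invariance, the degree of $Q(\cdot,T)$ on the slice of $\mathcal O$ at $T$ is independent of $T$. Consequently, for every $T$ there is a zero $\bfp(T)$.

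\pfstep{The limit.} Choose $T_j\to\infty$ such that $\bfp(T_j)$ converges, to $\bfp=(b,\bfc)$ say. By the continuation argument just used, the solution for $\bfp$ exists for all $t\geq0$. By Cauchy stability on finite intervals, it satisfies
\[
 \cN+\sup r^{\frac{n-1}2}|h|\lesssim\eps\qquad\text{on }[0,\infty)\times X .
\]
By \eqref{Eqv}, $\bfd(t)$ converges to some $x_\infty$, with $|\bfd(t)-x_\infty|\lesssim\eps\la t\ra^{1/2-\beta}=\eps\la t\ra^{-\alpha'}$. Sobolev embedding on unit cubes and intervals gives, for $|I|,j\leq j_0$,
\[
 |\pa^Ih|\lesssim\eps r^{3/2+\delta}\la u\ra^{-\beta},\qquad|v^{(j)}|\lesssim\eps\la t\ra^{-\beta}.
\]
This proves the last statement of the theorem.

The same bound gives $|h|\lesssim\eps t^{-\alpha'}$ for $r\leq t^{2\alpha'/3}$, because $\alpha'<\frac12-2\delta$. For $r\geq t^{2\alpha'/3}$, this decay follows from $|h|\lesssim\eps r^{-3/2}$. Finally, $|\bar g-g_b(\cdot-x_\infty)|\lesssim r^{1-n}|\bfd(u)-x_\infty|$. Undo the time translation, and join the solution to the boost of $g'$; the two agree on their overlap by uniqueness. This proves \eqref{EqDecay}.
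\end{proof}

\end{document}
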